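# Tight Competitive Ratios for Online Optimization over the Positive Semidefinite Cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Primal-dual methods for online conic optimization rely on prices that move monotonically in the order of the cone. On the positive semidefinite cone most price functions, including the exponential, lack this property. We determine what online algorithms can achieve without it. For covering semidefinite programs with a matrix variable, packing semidefinite programs with a matrix budget, and load balancing in the spectral norm, the optimal loss in dimension $n$ is $(1/\pi^2+o(1))\ln^2 n$. The corresponding linear problems have loss $\Theta(\ln n)$. Our algorithms are deterministic and efficient, and the lower bounds hold for randomized algorithms. We then consider maximizing $\operatorname{tr}h(U)$ for an arbitrary concave nondecreasing $h$. We give a formula for the optimal dimension-free competitive ratio, up to an absolute constant, and show that the greedy algorithm with an operator monotone smoothing attains it. In particular, online A-optimal experiment design has no constant competitive ratio, and we find the exact order of its ratio.

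## 1 Introduction

Let $h:\mathbb R_+\to\mathbb R_+$ be continuous, concave, nondecreasing and not identically zero, with $h(0)=0$. Consider the problem

$$\text{maximize}\quad \operatorname{tr}h\Big(\sum_{t=1}^m A_t\Big)\qquad\text{subject to}\quad A_t\in F_t,\quad t\in[m],\tag{1}$$

where each $F_t$ is a compact convex subset of the cone $S^n_+$ of positive semidefinite matrices. The set $F_t$ is revealed in round $t$, and $A_t$ must be chosen before the next round. The competitive ratio is the worst-case ratio of the online objective value to the offline optimum. For randomized algorithms we use the expected value against an oblivious adversary.

Problem (1) is the conic problem of Eghbali and Fazel [7] on $S^n_+$ with a trace objective. With diagonal matrices it contains adwords [15] and adwords with concave returns [6]. The choices $h(u)=\ln(1+u)$ and $h(u)=u/(1+u)$ give D-optimal and A-optimal experiment design.

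We also study the semidefinite versions of three basic online linear problems. In *packing*,

$$\text{maximize}\quad\sum_t c_t\qquad\text{subject to}\quad \sum_t B_t\preceq I,\quad (c_t,B_t)\in F_t.\tag{2}$$

Here $F_t\subset\mathbb R\times S^n_+$ is compact, convex and contains $(0,0)$. Its elements satisfy $\theta\operatorname{tr}B\le c\le l\operatorname{tr}B$ for known $0<\theta\le l$. In *covering*, nonzero matrices $A_t\in S^n_+$ arrive online in the problem

$$\text{minimize}\quad\operatorname{tr}Y\qquad\text{subject to}\quad\langle A_t,Y\rangle\ge1\ \text{ for all }t,\quad Y\succeq0.\tag{3}$$

Each constraint must be satisfied on arrival, and $Y$ may only increase in the semidefinite order. Any cost $\langle C,Y\rangle$ with $C\succ0$ reduces to the trace by a change of basis. In *load balancing*, with $F_t$ as in (1),

$$\text{minimize}\quad\Big\|\sum_t A_t\Big\|\qquad\text{subject to}\quad A_t\in F_t.\tag{4}$$

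The diagonal cases are well understood. Packing, covering and load balancing lose a logarithmic factor [2, 3, 4], and (1) has ratio at least $1-1/e$ for every $h$ [6].

On a general cone, the analysis of [7] needs a surrogate objective whose gradient reverses the order of the cone. Eghbali, Saunderson and Fazel [8] used Löwner's theorem to parametrize such surrogates on $S_+^n$, and optimized over them. They handled a scalar budget and mentioned matrix budgets as future work. To our knowledge, two questions have remained open. What are the optimal ratios for (2)–(4), where exponential prices are not monotone? And for (1), can any algorithm do substantially better than these surrogates?

Section 2 answers the first question. The optimal loss is $(1/\pi^2+o(1))\ln^2n$, including the leading constant (Theorem 1). Section 3 answers the second. For every $h$, Löwner smoothing is within an absolute constant of the best dimension-free ratio of any randomized algorithm, and that ratio has an explicit formula (Theorem 2). In dimension $n$, the worst ratio over all $h$ is $\Theta(1/\sqrt n)$, and A-optimal design attains it (Theorem 3).

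**Notation.** We write $\langle A,B\rangle=\operatorname{tr}(AB)$, $\|A\|$ for the operator norm, $\lambda_1(A)\ge\dots\ge\lambda_n(A)$ for the eigenvalues, and $A+s$ for $A+sI$. Offline optimal choices carry a star, and $P^\star$ is the offline optimum. Concavity gives $h(cu)\le c\,h(u)$ for $c\ge1$ and $h(u+v)\le h(u)+h(v)$. By Jensen's inequality, in any orthonormal basis,

$$\operatorname{tr}h(U)\le\sum_i h(U_{ii}).\tag{5}$$

### 1.1 Three algorithms

The first two algorithms maintain a positive definite matrix $Y$ and increase it by multiples of $Y^{1/2}AY^{1/2}$. On diagonal matrices this is the usual multiplicative update. In general $Y$ is monotone by construction, but it depends on the order of the arrivals and not only on their sum.

**Algorithm 1 (covering).** Parameter $\varepsilon\le1/4$. Initialize $Y=I/(n\|A_1\|)$. In round $t$, while $\langle A_t,Y\rangle<1$, set

$$x=\varepsilon/\|A_t\|,\qquad \Delta=xY^{1/2}A_tY^{1/2},\qquad Y\leftarrow Y+\Delta+\tfrac{\varepsilon}{n}(\operatorname{tr}\Delta)I.$$

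**Algorithm 2 (packing and load balancing).** Parameters $\varepsilon$, $\eta$, $\Gamma$ and an initial matrix $Y=Y_0$. In round $t$, set $r=1$. While $r>0$, set

$$(c,B)\in\arg\max_{F_t}\big(c-\langle Y,B\rangle\big),\qquad x=\min\{r,\ \varepsilon/\|B\|\},$$

$$Y\leftarrow Y+\eta x\,Y^{1/2}BY^{1/2},\qquad r\leftarrow r-x.$$

Play $\Gamma^{-1}\sum x\,(c,B)$, where the sum is over the steps of the round. For load balancing, take $c=0$ and $\Gamma=1$.

The third algorithm is the simultaneous greedy algorithm of [7], with a smoothing of the kind used in [8]. A *Löwner smoothing* is a finite function $h_S(u)=\int_0^u y$ with

$$y(u)=a+\int_{(0,\infty)}\frac{2s}{u+s}\,d\mu(s),\tag{6}$$

where $a\ge0$ and $\mu$ is a nonnegative measure. The value $y(0)$ may be infinite.

**Algorithm 3 (greedy with smoothing).** In round $t$, choose $A_t\in\arg\max_{A\in F_t}\operatorname{tr}h_S\big(A+\sum_{s<t}A_s\big)$.

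## 2 Competitive ratio bounds for matrix constraints

**Theorem 1.** *The following hold, where $o(1)$ refers to $n\to\infty$ and $n\ge 2$.*

*(a) For covering, Algorithm 1 has competitive ratio at most $(1/\pi^2+o(1))\ln^2n$. Every randomized algorithm has ratio at least $(\ln(2n)-1)^2/\pi^2$.*

*(b) For load balancing, suppose the optimum is known to be at most $1$. Algorithm 2 has load at most $(1/\pi^2+o(1))\ln^2n$. Every randomized algorithm has expected load at least $(\ln(2n)-1)^2/\pi^2$ on some instance. The same bounds hold, with a deterministic algorithm, when the choices must come from finite sets.*

*(c) For packing, Algorithm 2 has competitive ratio at least $(\pi^2-o(1))/\ln^2(nl/\theta)$. No randomized algorithm has ratio above $(\pi^2+o(1))/\ln^2n$, even when $l=\theta$.*

Part (c) is thus asymptotically exact when $l/\theta=n^{o(1)}$. If the optimum in (b) is unknown, we can restart whenever the offline optimum of the revealed rounds passes a power of two. This costs a factor $4$, so the ratio is still $\Theta(\ln^2 n)$.

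### 2.1 Analysis of the algorithms

Define $\kappa(N)=(4+\ln N)^2/\pi^2$. The next lemma replaces the scalar identity $\int dY/Y=\ln Y$. It sharpens a bound of Xie et al. [20]. The proofs of all lemmas are in the appendix.

**Lemma 1.** *Let $a>0$ and $N\ge1$. Suppose $aI\preceq Y_0$, $Y_M\preceq aNI$, and, for $0\le i<M$,*

$$0\preceq\Delta_i\preceq\varepsilon Y_i,\qquad Y_i+\Delta_i\preceq Y_{i+1}.$$

*Then $\sum_{i<M}Y_i^{-1/2}\Delta_iY_i^{-1/2}\preceq(1+\varepsilon)\kappa(N)I$.*

We number the steps of an algorithm consecutively across rounds. Step $i$ belongs to round $t(i)$ and changes $Y_i$ to $Y_{i+1}$. The step sizes ensure that $\Delta_i\preceq\varepsilon Y_i$ in both algorithms, where $\Delta_i=\eta x_iY_i^{1/2}B_iY_i^{1/2}$ in Algorithm 2.

**Proof of the guarantee in (a).** Take $\varepsilon=1/(4+\ln n)$. A step adds $(1+\varepsilon)\operatorname{tr}\Delta$ to the trace, and it adds a matrix that dominates $\frac\varepsilon n(\operatorname{tr}\Delta)I$. By induction,

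$$Y_i\succeq\frac{\varepsilon}{2n}(\operatorname{tr}Y_i)\,I.\tag{7}$$

Since $\varepsilon\lambda_n(Y)\le\operatorname{tr}\Delta\le\varepsilon\operatorname{tr}Y$, each step multiplies the trace by a factor between $1+\varepsilon^2/(2n)$ and $2$. By (7), every round therefore terminates.

Let $\tau$ be the final trace, and let $j$ be the first index with $\operatorname{tr}Y_j\ge\varepsilon\tau$. The first constraint gives $\operatorname{tr}Y_0=1/\|A_1\|\le P^\star$, so $\operatorname{tr}Y_j\le2\varepsilon\tau+P^\star$.

By (7), Lemma 1 applies to the steps $i\ge j$ with $N=2n/\varepsilon^2$. It gives $\sum_{i\ge j}x_iA_{t(i)}\preceq(1+\varepsilon)\kappa(N)I$. Hence

$$\sum_{i\ge j}x_i\le\Big\langle Y^\star,\sum_{i\ge j}x_iA_{t(i)}\Big\rangle\le(1+\varepsilon)\kappa(N)P^\star.$$

Steps occur only on violated constraints, so $\operatorname{tr}\Delta_i=x_i\langle A_{t(i)},Y_i\rangle\le x_i$. It follows that

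$$(1-2\varepsilon)\,\tau\le\big(1+(1+\varepsilon)^2\kappa(2n/\varepsilon^2)\big)P^\star.$$

This is the claimed bound. The total number of steps is $O(n\varepsilon^{-2}\ln(\tau/\operatorname{tr}Y_0))$. ∎

**Proof of the guarantee in (b).** Take $\varepsilon=1/(4+\ln n)$, $\eta=1-\varepsilon$ and $Y_0=I$. The step sizes in a round sum to at most one, and $Y_i$ is increasing. So after any number $M$ of steps,

$$\operatorname{tr}Y_M-n=\eta\sum_{i<M}x_i\langle Y_i,B_i\rangle\le\eta\sum_{i<M}x_i\langle Y_i,A^\star_{t(i)}\rangle\le\eta\Big\langle Y_M,\sum_tA_t^\star\Big\rangle\le\eta\operatorname{tr}Y_M.$$

Thus $\operatorname{tr}Y_M\le n/\varepsilon$, and Lemma 1 gives

$$\Big\|\sum_ix_iB_i\Big\|\le\frac{1+\varepsilon}{1-\varepsilon}\,\kappa(n/\varepsilon)=(1/\pi^2+o(1))\ln^2n.$$

A step that does not end its round raises the trace by at least $\eta\varepsilon$. There are therefore $m+O(n/\varepsilon^2)$ steps.

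Now suppose the choices must come from finite sets, and some such choice has load at most $1$. Discard all options of norm greater than $1$. Run Algorithm 2 on the convex hulls of the remaining options, and let $\bar A_t$ be its output.

We round with a pessimistic estimator, as in [19]. Put $\delta=1/\sqrt{\ln n}$ and $H_0=0$. In round $t$, choose the option $A$ that minimizes $\operatorname{tr}e^{H_t}$, where

$$H_t=H_{t-1}+\delta A-(e^\delta-1)\bar A_t.$$

We use the following consequence of Lieb's concavity theorem [18, Corollary 3.3]. For a fixed symmetric $H$ and a random symmetric $X$,

$$\mathbb E\operatorname{tr}e^{H+X}\le\operatorname{tr}e^{H+\log\mathbb Ee^X}.$$

Let $A$ be a random option with mean $\bar A_t$. Since $0\preceq A\preceq I$, we have

$$\log\mathbb Ee^{\delta A}\preceq\log\big(I+(e^\delta-1)\bar A_t\big)\preceq(e^\delta-1)\bar A_t.$$

So some option gives $\operatorname{tr}e^{H_t}\le\operatorname{tr}e^{H_{t-1}}$, and consequently $H_m\preceq(\ln n)I$. The rounded load is at most

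$$\frac{e^\delta-1}{\delta}\Big\|\sum_t\bar A_t\Big\|+\frac{\ln n}{\delta}=(1/\pi^2+o(1))\ln^2n.\qquad∎$$

**Proof of the guarantee in (c).** Put $\nu=nl/\theta$, and take $\varepsilon=1/(4+\ln\nu)$, $\eta=1$ and $Y_0=\varepsilon\theta I$. After $M$ steps, let

$$v=\sum_{i<M}x_ic_i,\qquad U=\sum_{i<M}x_iB_i,\qquad w=\operatorname{tr}(Y_M-Y_0)=\sum_{i<M}x_i\langle Y_i,B_i\rangle.$$

Since $(0,0)\in F_t$, we have $w\le v$. Lemma 1 applies with $N=1+w/(\varepsilon\theta)$ and gives $U\preceq(1+\varepsilon)\kappa(N)I$. Then $w\le v\le l\operatorname{tr}U\le2ln\,\kappa(N)$, where $ln$ is the product of $l$ and $n$. That is,

$$N\le1+2\nu\kappa(N)/\varepsilon.$$

Let $\bar N$ be the largest solution of this inequality. It depends only on $\nu$. Since $\kappa(N)=O(\sqrt N)$, we first get $\ln\bar N=O(\ln\nu)$, and then $\bar N=O(\nu\ln^3\nu)$.

Set $\Gamma=(1+\varepsilon)\kappa(\bar N)\ge1$. The points played lie in $F_t$ and respect the budget. A step that does not end its round raises $w$ by at least $\varepsilon^2\theta$, so there are at most $m+\bar N/\varepsilon$ steps.

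At each step, $c^\star_{t(i)}-\langle Y_i,B^\star_{t(i)}\rangle\le c_i-\langle Y_i,B_i\rangle$. Multiply by $x_i$ and sum over the whole run. With $U^\star=\sum_tB^\star_t\preceq I$ and $Y_i\preceq Y_M$, this gives

$$P^\star-\langle Y_M,U^\star\rangle\le v-w.$$

Also $\langle Y_M,U^\star\rangle\le\varepsilon\theta\operatorname{tr}U^\star+w\le\varepsilon P^\star+w$. Hence $v\ge(1-\varepsilon)P^\star$. The algorithm earns $v/\Gamma$, and $\Gamma=(1/\pi^2+o(1))\ln^2\nu$. ∎

### 2.2 Lower bounds

One random instance serves for all three problems. Define

$$W_{jt}=\frac1{\pi(t-j+1/2)},\qquad j,t\in[n].$$

For $\sigma\in\{\pm1\}^n$, let $b_t(\sigma)$ be the vector with coordinates $\sigma_jW_{jt}$. Put

$$w_t=\sum_jW_{jt}^2,\qquad g_t=\frac1n\Big(\sum_{j\le t}W_{jt}\Big)^2.$$

**Lemma 2.** *For every $\sigma$ we have $\sum_tb_t(\sigma)b_t(\sigma)^T\preceq I$. Moreover, $w_t\le1$, $\sum_tw_t\ge n-O(\ln n)$, and*

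$$g_t\ge\frac{\ln^2(2t+1)}{\pi^2n},\qquad\sum_tg_t\ge\frac{(\ln(2n)-1)^2}{\pi^2}.$$

**Proof of the lower bounds in Theorem 1.** Draw $\sigma$ uniformly at random, and let $\xi=\sigma/\sqrt n$. The input in round $t$ will depend only on $\sigma_1,\dots,\sigma_t$. Write $\mathbb E_t$ for expectation conditional on these signs and on the algorithm's randomness. It suffices to bound the expected performance on this distribution.

*Covering.* Let $M_t=\mathbb E_t\,b_t(\sigma)b_t(\sigma)^T$ and $p_t=\mathbb E_t\,b_t(\sigma)$. Present the constraint $\langle M_t/g_t,Y\rangle\ge1$. We have $M_t\succeq p_tp_t^T$ and $\langle\xi,p_t\rangle^2=g_t$. So $\xi\xi^T$ is feasible, and $P^\star\le1$.

Let $Y^{(t)}$ be the algorithm's matrix after round $t$. By Lemma 2 and monotonicity,

$$\mathbb E\operatorname{tr}Y^{(n)}\ge\sum_t\mathbb E\big\langle Y^{(t)},b_t(\sigma)b_t(\sigma)^T\big\rangle=\sum_t\mathbb E\langle Y^{(t)},M_t\rangle\ge\sum_tg_t.$$

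*Load balancing.* Let $\mathcal F_t$ consist of the matrices $b_t(\sigma')b_t(\sigma')^T$ for which $\sigma'$ agrees with $\sigma$ in the first $t$ coordinates. Let $F_t$ be its convex hull. Taking $\sigma'=\sigma$ in every round gives load at most $1$.

For any such $\sigma'$ determined by round $t$,

$$\mathbb E_t\langle\xi,b_t(\sigma')\rangle^2\ge\big(\mathbb E_t\langle\xi,b_t(\sigma')\rangle\big)^2=g_t.\tag{8}$$

By linearity, every online algorithm has $\mathbb E\|\sum_tA_t\|\ge\sum_t\mathbb E\,\xi^TA_t\xi\ge\sum_tg_t$.

*Packing.* For $t\le n/\ln n$, let $F_t=\{(0,0)\}$. For larger $t$, let $F_t$ be the convex hull of $(0,0)$ and the pairs $(w_t,B)$ with $B\in\mathcal F_t$. The value equals the trace, so $l=\theta=1$. By Lemma 2, $P^\star\ge(1-o(1))n$.

Let $x_t$ be the weight that the algorithm puts on the nonzero pairs. Feasibility and (8) give $\sum_tg_t\,\mathbb Ex_t\le1$. The expected value is therefore at most

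$$\sum_t\mathbb Ex_t\le\frac{\pi^2n}{\ln^2(2n/\ln n)}.\qquad∎$$

## 3 Smoothing of $h$ and the optimal competitive ratio

We return to problem (1). As in [7, 8], the algorithm may be given a bound $u_{\max}\in(0,\infty]$ on the norm of every feasible sum. Let $\rho_n(h,u_{\max})$ be the best competitive ratio of a randomized algorithm in dimension $n$, and let $\rho=\inf_n\rho_n$. Define

$$\beta=\max\Bigg\{1,\ \sup\frac{h(z)}{h(z/k)+\frac kL\,h(e^Lz)}\Bigg\},\tag{9}$$

where the supremum is over real $z>0$, $k\ge1$ and $L>0$ with $e^Lz\le u_{\max}$.

**Theorem 2.** *For every $h$ and $u_{\max}$,*

$$\frac1{30\beta}\le\rho(h,u_{\max})\le\frac{14}\beta.$$

*If $\beta<\infty$, Algorithm 3 with a suitable Löwner smoothing has ratio at least $1/(30\beta)$ in every dimension.*

### 3.1 Constructing the smoothing

The first lemma is the primal-dual argument of [7, 8], in a form that allows $y(0)=\infty$. We use the convention $0\cdot\infty=0$.

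**Lemma 3.** *Suppose a Löwner smoothing satisfies, for all finite $u,z\in[0,u_{\max}]$,*

$$h(z)\le\beta_1h(u)+z\,y(u),\qquad h_S(u)\le\beta_2h(u).\tag{10}$$

*Then Algorithm 3 has competitive ratio at least $1/(\beta_1+\beta_2)$.*

The second lemma shows that (9) is the only obstruction to solving (10).

**Lemma 4.** *If $\beta<\infty$, there is a Löwner smoothing that satisfies (10) with $\beta_1=2\beta$ and $\beta_2=28\beta$.*

### 3.2 A matching bound for all algorithms

In the hard instance, each round offers $K$ rank-one matrices, and their sizes grow geometrically. After the algorithm has chosen, one of the $K$ directions is rotated slightly. The offline solution always selects the direction about to be rotated, and gains a new eigenvalue of order $z$ in each round. The online algorithm finds this direction only with probability $1/K$.

**Lemma 5.** *For integers $K,T\ge1$ and $z>0$, there is a random instance of (1) in dimension $K+T$ with the following properties.*

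1. *Every feasible sum has norm at most $2\cdot4^Tz$.*
2. *The optimum is always at least $\frac49T\,h(z)$.*
3. *Every online algorithm has expected value at most $K\,h(2\cdot4^Tz)+\frac43T\,h(z/K)$.*

**Proof of Theorem 2.** Lemmas 3 and 4 give the guarantee for Algorithm 3.

For the other inequality, fix an admissible triple $(z,k,L)$, and let $\gamma$ be the fraction in (9). If $L<4$, then $\gamma\le L/k<4$, so $\rho\le1\le14/\gamma$.

If $L\ge4$, take $K=\lceil k\rceil\le2k$ and $T=\lfloor(L-\ln2)/\ln4\rfloor\ge L/3$. Then $2\cdot4^Tz\le e^Lz\le u_{\max}$ and $K/T\le6k/L$. Lemma 5 gives

$$\rho\le\frac94\cdot\frac{6\frac kL\,h(e^Lz)+\frac43\,h(z/k)}{h(z)}\le\frac{14}\gamma.$$

Take the supremum over triples and use $\rho\le1$. ∎

**Objectives that grow slowly.** Suppose $u_{\max}=\infty$ and $\liminf_{u\to\infty}h(u)/\ln u=0$. In (9), take $z=1$, let $L\to\infty$ along a sequence with $h(e^L)/L\to0$, and then let $k\to\infty$. This shows that $\beta=\infty$, so $\rho=0$. The logarithm of D-optimal design, which has a constant ratio [7], is therefore the slowest growth that permits one.

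### 3.3 Bounds in fixed dimension

**Theorem 3.** *(a) There is a deterministic algorithm, depending neither on $h$ nor on past rounds, with competitive ratio at least $1/(24\sqrt n)$ for every $h$.*

*(b) For $h(u)=u/(1+u)$ and for $h(u)=\min\{u,1\}$, and all $u_{\max}\ge e$,*

$$\rho_n(h,u_{\max})=\Theta\Big(1\big/\sqrt{\min\{n,\ \ln u_{\max}\}}\Big).$$

Write $\tau_j(A)=\sum_{i>j}\lambda_i(A)$. The algorithm in (a) uses a regularized form of the Kiefer–Wolfowitz argument [14].

**Lemma 6.** *Let $F\subset S^n_+$ be compact and convex, and let $j\in[n]$. There is $\bar A\in F$ such that every $A\in F$ satisfies $A\preceq8j\bar A+R$ for some $R\succeq0$ with $\operatorname{tr}R\le8\tau_j(\bar A)$.*

**Proof of Theorem 3.** (a) Take $j=\lceil\sqrt n\rceil$, and play the matrix of Lemma 6 in each round. Let $V$ and $U^\star$ be the online and offline sums.

The function $\tau_j$ is superadditive, because it is a minimum of linear functions. Summing over the rounds gives $U^\star\preceq8jV+R$ with $R\succeq0$ and

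$$\operatorname{tr}R\le8\tau_j(V)\le8n\lambda_j(V).$$

Apply (5) in an eigenbasis of $V$, followed by subadditivity of $h$ and Jensen's inequality:

$$\operatorname{tr}h(U^\star)\le8j\operatorname{tr}h(V)+n\,h\big(8\lambda_j(V)\big)\le\Big(8j+\frac{8n}j\Big)\operatorname{tr}h(V)\le24\sqrt n\,\operatorname{tr}h(V).$$

(b) The two functions agree within a factor of $2$, so we take $h(u)=\min\{u,1\}$.

Since $h(z/k)\ge h(z)/k$, the arithmetic-geometric mean inequality bounds the fraction in (9) by $\frac12\sqrt{L\,h(z)/h(e^Lz)}$. The quantity under the root is

- $Le^{-L}\le1$ if $e^Lz\le1$;
- $Lz\le z\ln(u_{\max}/z)\le1+\ln u_{\max}$ if $z\le1<e^Lz$;
- $L\le\ln u_{\max}$ if $z>1$.

Hence $\beta\le\sqrt{1+\ln u_{\max}}$. Theorem 2 and part (a) now give the lower bound on $\rho_n$.

For the upper bound, let $T=\lfloor\min\{n,\ln u_{\max}\}/4\rfloor$. There is nothing to prove if $T=0$. Otherwise use Lemma 5 with $K=\lceil\sqrt T\rceil$ and $z=1$, padding the matrices with zeros. This is allowed because $K+T\le n$ and $2\cdot4^T\le u_{\max}$. The resulting ratio is at most $(K+\frac43T/K)/(\frac49T)=O(1/\sqrt T)$. ∎

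## 4 Discussion and related work

**Online semidefinite programming.** Elad, Kale and Naor [9] obtained a logarithmic ratio for a different covering problem. Its variable is a vector, its matrices are known in advance, and only the right-hand side grows. Nikolov, Tang and Ullman [16] observed that exponential updates meet obstacles when the variable is a matrix, and overcame them for a particular program arising in matrix factorization. Theorem 1 shows that, for general covering with a matrix variable, a second logarithm is necessary and sufficient.

**Matrix inequalities.** In their analysis of adaptive gradient methods, Xie, Wang, Wu and Li [20, Lemmas 3.3 and 3.4] bounded a sum of the type in Lemma 1 by a product of two logarithms. Lemma 1 removes the dependence on dimension and has leading constant $1/\pi^2$, which Theorem 1 shows to be optimal.

The instance in Section 2.2 is built on the classical fact that triangular truncation has norm asymptotic to $(\ln n)/\pi$ [1]. Triangular truncation also underlies the sharpness [12] of Junge's noncommutative Doob inequality [11]. Kesselheim, Molinaro, Patton and Singla [13] derive online guarantees from martingale inequalities by a minimax argument. Combining their method with [11] should give a nonconstructive $O(\ln^2n)$ bound for fractional load balancing. Our proofs do not use this route.

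**Concave objectives.** On the orthant, the optimal ratio for each separable objective is known exactly [6, 7]. Patton [17] proved that $1-1/e$ is achievable for all concave objectives with diminishing returns. The surrogates (6), and the idea of optimizing over them, come from [8], whose model has a scalar budget in place of the sets $F_t$. What Theorem 2 adds is the formula (9) and the bound against all algorithms. Geometrically growing vectors, as in Lemma 5, also appear in lower bounds for online row sampling [5].

**What remains open.** Theorem 2 leaves an absolute constant undetermined. We have not determined the packing ratio when $l/\theta$ is superpolynomial in $n$, or the leading constant for load balancing with an unknown optimum. The hard sets $F_t$ in Section 2.2 have exponentially many vertices, although the covering instance has only $n$ constraints.

## Appendix

### A Proofs for Section 2

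**Proof of Lemma 1.** By scaling, assume $a=1$. Fix $s>0$, and put $Z=Y_i+s$ and $E=Z^{-1/2}\Delta_iZ^{-1/2}$. Since $0\preceq E\preceq\varepsilon I$, we have $I-(I+E)^{-1}\succeq E/(1+\varepsilon)$. Inversion reverses the semidefinite order, so

$$(Y_i+s)^{-1}-(Y_{i+1}+s)^{-1}\succeq Z^{-1}-(Z+\Delta_i)^{-1}\succeq\frac{Z^{-1}\Delta_iZ^{-1}}{1+\varepsilon}.$$

Summing over $i$, for every unit vector $\zeta$,

$$\sum_i\big\|\Delta_i^{1/2}(Y_i+s)^{-1}\zeta\big\|_2^2\le(1+\varepsilon)\Big(\frac1{1+s}-\frac1{N+s}\Big)\le(1+\varepsilon)\min\Big\{1,\frac1s,\frac N{s^2}\Big\}.$$

Now use the identity $Y^{-1/2}=\frac1\pi\int_0^\infty s^{-1/2}(Y+s)^{-1}ds$ and Minkowski's integral inequality:

$$\Big(\sum_i\big\|\Delta_i^{1/2}Y_i^{-1/2}\zeta\big\|_2^2\Big)^{1/2}\le\frac{\sqrt{1+\varepsilon}}\pi\Big(\int_0^1\frac{ds}{\sqrt s}+\int_1^N\frac{ds}s+\int_N^\infty\frac{\sqrt N\,ds}{s^{3/2}}\Big).$$

The three integrals sum to $4+\ln N$. Squaring proves the lemma. ∎

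**Proof of Lemma 2.** The function $ie^{-i\phi/2}$ on $[0,2\pi)$ has modulus one. Its Fourier coefficients are $1/(\pi(d+1/2))$ for $d\in\mathbb Z$. The matrix $W$ is therefore a finite section of a unitary convolution operator on $\ell_2(\mathbb Z)$. Hence $\|W\|\le1$ and $w_t\le1$. With $D=\operatorname{diag}(\sigma)$,

$$\sum_tb_t(\sigma)b_t(\sigma)^T=DWW^TD\preceq I.$$

The squared Fourier coefficients sum to $1$, and column $t$ of $W$ contains those with $t-n\le d\le t-1$. So $1-w_t=O(1/t+1/(n-t+1))$, and these errors sum to $O(\ln n)$.

Next,

$$\pi\sum_{j\le t}W_{jt}=\sum_{d=0}^{t-1}\frac1{d+1/2}\ge\int_0^t\frac{dx}{x+1/2}=\ln(2t+1).$$

This gives the bound on $g_t$. Finally, by Cauchy–Schwarz and $n!\ge(n/e)^n$,

$$\pi^2\sum_tg_t\ge\Big(\frac1n\sum_t\ln(2t)\Big)^2\ge(\ln(2n)-1)^2.\qquad∎$$

### B Proofs for Section 3

**Proof of Lemma 3.** Let $V_t=\sum_{r\le t}A_r$ and $\phi_s(U)=\ln\det(I+U/s)$. Then

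$$\operatorname{tr}h_S(U)=a\operatorname{tr}U+\int2s\,\phi_s(U)\,d\mu(s).$$

Each $\phi_s$ is concave, with gradient $(U+s)^{-1}$. Moving $A_t$ toward $A_t^\star$ does not increase $\operatorname{tr}h_S(V_t)$. As the step length decreases to zero, the difference quotients of $\phi_s$ increase to the directional derivative. Monotone convergence gives

$$a\operatorname{tr}(A^\star_t-A_t)+\int2s\,\big\langle(V_t+s)^{-1},A_t^\star-A_t\big\rangle\,d\mu(s)\le0.$$

By concavity, $\langle(V_t+s)^{-1},A_t\rangle\le\phi_s(V_t)-\phi_s(V_{t-1})$. Also $(V_m+s)^{-1}\preceq(V_t+s)^{-1}$. Summing over $t$, with $U^\star=\sum_tA_t^\star$,

$$a\operatorname{tr}U^\star+\int2s\,\big\langle(V_m+s)^{-1},U^\star\big\rangle\,d\mu(s)\le\operatorname{tr}h_S(V_m).$$

Let $u_i$ be the eigenvalues of $V_m$, and let $z_i$ be the diagonal entries of $U^\star$ in a corresponding eigenbasis. All of them lie in $[0,u_{\max}]$. The last display says that $\sum_iz_iy(u_i)\le\sum_ih_S(u_i)$. By (5) and (10),

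$$\operatorname{tr}h(U^\star)\le\sum_ih(z_i)\le(\beta_1+\beta_2)\sum_ih(u_i).\qquad∎$$

**Proof of Lemma 4.** For $v,u>0$ define

$$p(v)=\sup_{0<z\le u_{\max}}\frac{\big(h(z)-2\beta h(v)\big)_+}z,\qquad Q(u)=\sup_{0<v\le u}v\,p(v).$$

The function $p$ is nonincreasing. Only points $z>v$ contribute to $p(v)$, and for them $h(z)/z\le h(v)/v$. So $Q\le h$.

*Step 1: construction of $y$.* The function $Q$ is nondecreasing. Since $p$ is nonincreasing, $Q(r)\le(r/u)Q(u)$ for $r\ge u$. Thus $Q(r)\le(1+r/u)Q(u)$ for all $r,u>0$. The right side is affine in $r$, so the least concave majorant $\tilde Q$ satisfies $Q\le\tilde Q\le2Q$. This is a standard step in interpolation theory [10].

The function $\tilde Q$ is concave and nonnegative on $(0,\infty)$, with $\tilde Q(0+)=0$. It therefore has a representation

$$\tilde Q(u)=au+\int\min\{u,s\}\,d\mu(s),\qquad a\ge0,\quad\mu=-\tilde Q''\ge0.$$

Define $y$ by (6) with this $a$ and $\mu$. Since $\min\{u,s\}\le2us/(u+s)\le2\min\{u,s\}$,

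$$Q(u)\le u\,y(u)\le4Q(u).\tag{11}$$

In particular $y\ge p$. This is the first inequality in (10) for $u>0$, and the case $u=0$ follows by taking a limit.

*Step 2: a bound on $Q$.* We claim that

$$Q(r)\ln(u/r)\le(2\beta+1/e)\,h(u)\qquad\text{for }0<r\le u\le u_{\max}.\tag{12}$$

Take $v\le r$ and $z\le u_{\max}$ with $h(z)>2\beta h(v)$, and put $k=z/v>1$. It suffices to bound $(h(z)/k)\ln(u/v)$ by the right side of (12).

If $z\ge u$, then $h(z)/k\le(v/u)h(u)$. The quantity is then at most $h(u)/e$.

If $z<u$, put $L=\ln(u/z)$. By (9), $h(z)\le\beta h(v)+\beta(k/L)h(u)$. Since $\beta h(v)<h(z)/2$, we get $L\,h(z)/k\le2\beta h(u)$. Therefore

$$\frac{h(z)}k\ln\frac uv=\frac{h(z)}k(L+\ln k)\le2\beta h(u)+\frac{h(u)}e.$$

*Step 3: a bound on $h_S$.* Given a finite $u\in(0,u_{\max}]$, choose $u'<u$ with $h(u')=h(u)/2$. Since $2\beta h(u')\ge h(u)$, only points $z>u$ contribute to $p(u')$. Hence $p(u')\le h(u)/u$.

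For $r\in[u',u]$ we have $Q(r)\le Q(u')+r\,p(u')$. By (12),

$$\int_{u'}^u\frac{Q(r)}r\,dr\le Q(u')\ln\frac u{u'}+u\,p(u')\le(2\beta+1/e+1)\,h(u)\le3.5\,\beta h(u).$$

Repeat this with $u'$ in place of $u$, and so on. The values of $h$ halve each time, and the points tend to $0$. Summing gives $\int_0^uQ(r)\,dr/r\le7\beta h(u)$. By (11), $h_S(u)\le28\beta h(u)$. Since $y$ is nonincreasing, $h_S$ is also finite beyond $u_{\max}$. ∎

**Proof of Lemma 5.** Let $f_1,\dots,f_K,q_1,\dots,q_T$ be an orthonormal basis. Draw $i_1,\dots,i_T$ independently and uniformly from $[K]$. For $t\le T+1$ and $i\in[K]$, put

$$d_{t,i}=f_i+\sum_{s<t:\ i_s=i}2^{-s}q_s.$$

For $t\le T$, let $F_t$ be the convex hull of the matrices $z4^td_{t,i}d_{t,i}^T$, $i\in[K]$. This set depends only on $i_1,\dots,i_{t-1}$.

*Property 1.* We have $\|d_{t,i}\|_2^2\le4/3$ and $\sum_{t\le T}4^t\le\frac434^T$. Every feasible sum therefore has norm at most $\frac{16}94^Tz$.

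*Property 2.* Let $B$ be the matrix with columns $b_t=2^td_{t,i_t}$. Choosing index $i_t$ in round $t$ gives the sum $zBB^T$.

If round $t$ is the first with index $i_t$, then $2^{-t}b_t=f_{i_t}$. Otherwise, let $t'$ be the latest earlier round with the same index. Then $2^{t'-t}b_t-b_{t'}=q_{t'}$.

These $T$ identities produce distinct basis vectors. So $BS$ has orthonormal columns, where $S$ is a diagonal matrix with entries in $(0,1/2]$ minus a partial permutation matrix. Since $\|S\|\le3/2$,

$$B^TB=S^{-T}S^{-1}\succeq\tfrac49I.$$

Thus $zBB^T$ has $T$ eigenvalues of at least $4z/9$, and $h(4z/9)\ge\frac49h(z)$.

*Property 3.* Let $\Pi$ be the orthogonal projection onto the complement of the span of $d_{T+1,1},\dots,d_{T+1,K}$. It has rank $T$. Since $\Pi d_{T+1,i}=0$,

$$4^t\|\Pi d_{t,i}\|_2^2\le4^t\|d_{T+1,i}-d_{t,i}\|_2^2=\sum_{s\ge t}4^{t-s}\,\mathbf 1\{i_s=i\}.$$

The right side has mean at most $4/(3K)$. It is independent of the weights that the algorithm chooses in round $t$. The online sum $V$ therefore satisfies $\mathbb E\operatorname{tr}(\Pi V)\le4zT/(3K)$.

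Apply (5) in a basis adapted to $\Pi$, and use Jensen's inequality:

$$\operatorname{tr}h(V)\le K\,h(\|V\|)+T\,h\big(\operatorname{tr}(\Pi V)/T\big).$$

Take expectations, and use Property 1, Jensen's inequality and $h(4z/(3K))\le\frac43h(z/K)$. ∎

**Proof of Lemma 6.** For $\gamma>0$, let $A_\gamma$ maximize $\ln\det(A+\gamma)$ over $F$. The maximizer is unique by strict concavity, and hence continuous in $\gamma$. Put

$$D(\gamma)=\big\langle(A_\gamma+\gamma)^{-1},A_\gamma\big\rangle.$$

For every $A\in F$, first-order optimality gives

$$\big\langle(A_\gamma+\gamma)^{-1},A\big\rangle\le D(\gamma),\qquad\text{and hence}\qquad A\preceq D(\gamma)(A_\gamma+\gamma).\tag{13}$$

If $D(\gamma)<2j$ for all $\gamma$, let $\bar A$ be a limit point of $A_\gamma$ as $\gamma\to0$. Then $A\preceq2j\bar A$ for every $A\in F$, and we take $R=0$.

Otherwise $D(\gamma)=2j$ for some $\gamma$, because $D$ is continuous and tends to $0$ as $\gamma\to\infty$. Take $\bar A=A_\gamma$. Then

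$$2j=\sum_i\frac{\lambda_i(\bar A)}{\lambda_i(\bar A)+\gamma}\le j+\frac{\tau_j(\bar A)}\gamma,$$

so $j\gamma\le\tau_j(\bar A)$.

Let $\Pi$ be the spectral projection of $\bar A$ for $[\gamma,\infty)$, and let $\Pi'=I-\Pi$. Every $A\succeq0$ satisfies $A\preceq2\Pi A\Pi+2\Pi'A\Pi'$. For $A\in F$, (13) gives

$$\Pi A\Pi\preceq2j\,\Pi(\bar A+\gamma)\Pi\preceq4j\bar A.$$

Since $\Pi'\preceq2\gamma(\bar A+\gamma)^{-1}$, (13) also gives $\operatorname{tr}(\Pi'A)\le4j\gamma\le4\tau_j(\bar A)$. Take $R=2\Pi'A\Pi'$. ∎
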